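# The Dedieu–Sernesi conjecture holds exactly in genus at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every integral curve of geometric genus $g\ge5$, in any class on any complex projective K3 or abelian surface, deforms to a nodal curve of the same geometric genus. Dedieu and Sernesi conjectured this for $g\ge1$ on K3 surfaces and for $g\ge3$ on abelian surfaces. We show that their conjecture fails in every remaining genus. In genus four it fails precisely on the surfaces rationally dominated by $E\times E$, where $E$ is the elliptic curve with $j=0$.

## 1. Introduction

Let $X$ be a complex projective K3 or abelian surface. For $\xi\in\mathrm{NS}(X)$, let $V^\xi_g$ be the reduced variety of integral curves of class $\xi$ and geometric genus $g$. A *maximal family of genus $g$* is an irreducible component of some $V^\xi_g$.

In the projective plane, the general member of a maximal family is nodal, by theorems of Arbarello–Cornalba and Zariski. Dedieu and Sernesi proposed the following analogue.

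**Conjecture** [DS, Conjecture C]. *On a K3 (resp. abelian) surface, the general member of every maximal family of genus $g\ge1$ (resp. $g\ge3$) is nodal.*

The K3 case had been stated as [C1, Lemma 3.1], but [DS] found a gap in the proof. The best previous results known to us are these.

* Dedieu and Sernesi [DS] proved that the general member is immersed, and that it is nodal if its normalization has gonality at least four. They also treated the primitive class of a very general K3 surface for $g>p_a/2$.
* Knutsen, Lelli-Chiesa and Mongardi [KLM] proved the conjecture for $g\ge5$ in the primitive class of a general polarized abelian or K3 surface.
* Chen [C2] proved it for all $g$ in the primitive class of a general polarized K3 surface.

Thus the unconditional results need both a general surface and a primitive class. We remove both hypotheses and decide the conjecture in every genus. A singularity is *ordinary* if its branches are smooth and pairwise transverse.

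**Theorem 1.** *Let $C$ be the general member of a maximal family of genus $g\ge3$ on any K3 or abelian surface.*

1. *If $g\ge5$, then $C$ is nodal.*
2. *If $g=4$ (resp. $g=3$), then $C$ has only ordinary singularities, of multiplicity at most $3$ (resp. $4$).*
3. *If the normalization of $C$ is hyperelliptic, then $C$ is nodal.*

Put $\epsilon=e^{\pi i/3}$ and $E=\mathbf C/\mathbf Z[\epsilon]$.

**Theorem 2.** *A K3 or abelian surface $X$ carries a maximal family of genus $4$ with non-nodal general member if and only if there is a dominant rational map $E\times E\dashrightarrow X$.*

Such a surface has transcendental lattice of rank two. So the conjecture holds in genus four whenever the Picard number is not maximal. It fails on $E\times E$ and on its Kummer surface.

**Theorem 3.** *The conjecture fails in genus $3$ on every abelian surface, in genera $2$ and $3$ on every projective Kummer surface, and in genus $1$ on some K3 surface.*

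The examples also show that both multiplicity bounds in Theorem 1 are attained. We do not settle the separate question of whether nodality holds for $g\le3$ in non-primitive classes on a *very general* K3 surface.

**Method.** We take the trace of the holomorphic two-form along a pencil on the curve. This idea is Mumford's [M]. His theorem was used in [FKP, K] to bound families of hyperelliptic curves, and [KLM] likewise proceeds by bounding families of low gonality. Such bounds cannot suffice here: on a K3 double plane, preimages of rational plane curves form maximal families of hyperelliptic curves of unbounded genus. Instead, we evaluate the trace on the member of the pencil that lies over the singular point. In genus four, a persistent triple point then leads to a system of differential equations, from which we recover $E\times E$.

## 2. The trace form

Fix a holomorphic symplectic form $\omega$ on $X$. We use the following standard facts [DS, §§1, 2 and 4.2].

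* A family of distinct integral curves of geometric genus $g$ on $X$ has dimension at most $g$.
* If $g\ge1$ (or $g\ge2$ for abelian $X$), every maximal family $V$ has dimension $g$.
* Over a smooth dense open subset of such a $V$, the normalizations form a smooth family $\pi:\mathcal C\to V$. It comes with a map $f:\mathcal C\to X$ that is an immersion on each fibre $C_v$, and the characteristic maps $T_vV\to H^0(C_v,N_{f_v})$ are bijective.

Put $\Omega=f^*\omega$. For $w\in T_vV$, define a one-form on $C_v$ by
$$\sigma_w(\tau)=\Omega(\tilde w,\tau),\qquad \tau\in T_cC_v,$$
where $\tilde w\in T_c\mathcal C$ is any lift of $w$. The map $w\mapsto\sigma_w$ identifies $T_vV$ with $H^0(K)$, where $K=K_{C_v}$. We have $\sigma_w(c)=0$ exactly when $df(\tilde w)$ is tangent to the branch $f(C_v,c)$. Since $K$ has no base points, $f$ is a submersion. Write $\mathrm{ev}_c$ for evaluation at $c$, a functional on $H^0(K)$ defined up to a scalar.

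The locus of pairs $c\ne c'$ in a fibre with $f(c)=f(c')$ is quasi-finite over $V$. Shrink $V$ so that this locus and its projection to $\mathcal C$, with their reduced structures, are finite étale over $V$. We may also assume that, on each component, the two branches are tangent everywhere or nowhere. Now replace $V$ by a small ball. A singular point with $m$ branches is then described by disjoint sections $p_1,\dots,p_m$ of $\pi$ with
$$f\circ p_1=\dots=f\circ p_m=:x:V\to X .$$
Using $dp_i(w)$ as the lift of $w$ gives
$$\sigma_w(\tau)=\omega\bigl(dx(w),df(\tau)\bigr)\qquad(\tau\in T_{p_i}C_v).\tag{1}$$
In particular, all the functionals $\mathrm{ev}_{p_i}$ factor through $dx$.

**Lemma 2.1.** *If $dx(w)=0$ and $\sigma_w$ has a simple zero at $p_i$, then the tangent line to the $i$-th branch at $x$ has nonzero derivative along $w$.*

*Proof.* Choose coordinates with $\omega=dy_1\wedge dy_2$ in which the branch is a graph $y_2=G(y_1,v)$. Then $\sigma_w=-(\partial_wG)\,dy_1$. Since $dx(w)=0$, the derivative of the slope is $\partial_{y_1}\partial_wG$, which is nonzero at $p_i$. ∎

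**Lemma 2.2.** *Let $u:\mathcal C\to V\times\mathbf P^1$ be a finite map of degree $k$ over $V$. There is a holomorphic two-form $\beta$ on $V$ such that:*

1. *$\beta=\sum q_i^*\Omega$ whenever $q_1,\dots,q_k$ are disjoint local sections whose sum is a fibre of $u$ for each $v$;*
2. *for every reduced fibre $D\subset C_v$ of $u$, the space $H^0(K-D)$ is isotropic for $\beta$.*

*Proof.* The trace of a holomorphic form under a finite map of manifolds is holomorphic. Every holomorphic two-form on $V\times\mathbf P^1$ comes from $V$. So $\mathrm{Tr}_u\Omega=\mathrm{pr}_V^*\beta$ for some $\beta$. Restricting to the section $u\circ q_1$, over which $u$ is étale, gives (1).

For (2), extend the points of $D$ to such sections $q_i$. If $\sigma_w$ and $\sigma_{w'}$ vanish on $D$, then $d(fq_i)(w)$ and $d(fq_i)(w')$ both lie on the tangent line of the branch at $q_i$. Hence $q_i^*\Omega(w,w')=0$ for each $i$. ∎

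## 3. Proof of Theorem 1

Let $g\ge3$, and consider a singular point given by $p_1,\dots,p_m$.

### The non-hyperelliptic case

Here $K$ is very ample, so the $\mathrm{ev}_{p_i}$ are pairwise independent. By (1), the branches have distinct tangents, $dx$ is surjective, and the $p_i$ are collinear on the canonical curve. If $g=3$, this gives $m\le4$. If $g\ge4$, Clifford's theorem gives $m\le3$.

Suppose that $g\ge4$ and $m=3$, and put $D=p_1+p_2+p_3$. Then $|D|$ is a base-point-free pencil. Lemma 2.2(1) and formula (1) give
$$\beta=3x^*\omega,\qquad \ker\beta=\ker dx=H^0(K-D).\tag{2}$$
Let $D'\in|D|$ be general. The space $H^0(K-D')$ has dimension $g-2$ and is isotropic. Its image under $dx$ therefore has dimension at most one, so
$$h^0(K-2D)=h^0(K-D-D')\ge g-3>0 .$$
Thus $2D$ is a special divisor of degree six, and Riemann–Roch gives $h^0(2D)\ge4$. The equality case of Clifford's theorem forces
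$$2D\sim K,\qquad g=4.\tag{3}$$
This proves the theorem for non-hyperelliptic curves.

### The hyperelliptic case

Let $\iota$ be the hyperelliptic involution of $\mathcal C$, and apply Lemma 2.2 to the $g^1_2$. For general $c$, the hyperplane $\ker\mathrm{ev}_c$ is isotropic, so $\beta\wedge\mathrm{ev}_c=0$. These functionals span a space of dimension $g\ge3$. Hence $\beta=0$, that is,
$$\iota^*\Omega=-\Omega.\tag{4}$$

Suppose that the singular point is not a node. By (1), either two of the $\mathrm{ev}_{p_i}$ are proportional or three of them are dependent. Any three distinct points of a rational normal curve of degree $g-1\ge2$ are independent. So two of the sections are conjugate, say $p_2=\iota p_1$.

Now $2x^*\omega=\beta=0$. Since $\mathrm{ev}_{p_1}\neq0$, the map $dx$ has rank one, with kernel $\ker\mathrm{ev}_{p_1}$. All the $\mathrm{ev}_{p_i}$ are then proportional, so $m=2$. The two branches must therefore have a common tangent line $\lambda(v)$. By (1), this line is transverse to the image of $dx$.

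By (4), the submersions $f$ and $f\iota$ have the same kernel. Near a point $p_1(v)$ we can thus write $f\iota=\varphi f$, where $\varphi$ is a local biholomorphism of $X$ with $\varphi^*\omega=-\omega$. The map $\varphi$ fixes every nearby point $x(v)$. So $d\varphi_{x(v)}$ is the identity on the image of $dx$, and its other eigenvalue is $-1$.

As $\varphi$ sends the first branch to the second, $\lambda(v)$ is the $(-1)$-eigenline. It is therefore a holomorphic function of $x(v)$, and its derivative along $\ker dx$ vanishes.

But $p_1$ is not a Weierstrass point, so some $\sigma_w$ has a simple zero there. This $w$ lies in $\ker dx$, contradicting Lemma 2.1. ∎

**Corollary 3.1.** *Let $C$ be an integral curve of geometric genus $h$ on a K3 or abelian surface. For every $g$ with $\max(h,5)\le g\le p_a(C)$, the curve $C$ is a limit of integral nodal curves of geometric genus $g$.*

*Proof.* The Hilbert scheme is smooth of dimension $p_a$ at $C$. In the product of the versal deformation spaces of the singularities of $C$, the locus with total $\delta$-invariant at least $p_a-g$ has codimension $p_a-g$ at the origin [DH]. So $C$ lies on an irreducible family, of dimension at least $g$, of integral curves of genus at most $g$. By the dimension bound, its general member is general in a maximal family of genus $g$. Apply Theorem 1. ∎

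## 4. Counterexamples

**Lemma 4.1.** *Let $\rho:X'\dashrightarrow X$ be a dominant rational map, where each surface is K3 or abelian. The general member of a maximal family of genus $g\ge2$ on $X'$ maps birationally onto its image. These images are dense in a maximal family of genus $g$ on $X$.*

*Proof.* A curve in $X$ is the image of only finitely many curves in $X'$. So the images form an irreducible family of dimension $g$, and have genus at least $g$. Conclude by Riemann–Hurwitz. ∎

Suppose that $X'$ is abelian. Maximal families on $X'$ are invariant under translation, so the singular points of a general member lie where $\rho$ is a local isomorphism. Hence a counterexample on $X'$ gives one on every $X$ dominated by $X'$.

### Genera two and three

Let $A$ be any abelian surface. It is isogenous to the Jacobian $J$ of a smooth genus two curve $\Theta$. (For a product of elliptic curves, glue along the $2$-torsion [FK].)

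Multiplication by $2$ identifies the six Weierstrass points of $\Theta\subset J$. This well-known example [DS, KL] is a maximal family of genus two with a sixfold point. Its image on $\mathrm{Kum}(A)$ contradicts the conjecture in genus two.

Next, let $A'\to J$ be an isogeny of degree two. The preimage of $\Theta$ is a smooth connected curve of genus three, defining a polarization $\mathcal L$ of type $(1,2)$. The pencil $|\mathcal L|$ has a base scheme of length four. This scheme is invariant under the group $K(\mathcal L)\cong(\mathbf Z/2)^2$ of translations preserving $\mathcal L$, so it is a single orbit.

The translates of the smooth members form a maximal family of genus three. By Lemma 4.1, multiplication by $2$ turns it into a maximal family whose general member has a fourfold point. This gives counterexamples on $A$ and on $\mathrm{Kum}(A)$.

### Genus four

On $E\times E$, let $T_1,\dots,T_4$ be the two axes, the diagonal and the graph of $\epsilon$. This configuration is due to Hirzebruch [H]. Since $\epsilon$ and $1-\epsilon$ are units, $T_i\cdot T_j=1$ for $i\ne j$.

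Let $Y$ be the blow-up of the origin, with exceptional curve $\tilde B\sim K_Y$. The strict transforms $\tilde T_i$ are disjoint. Put
$$H=\tilde B+\sum\tilde T_i=\sum T_i-3\tilde B .$$
Then $H^2=H\cdot\tilde B=3$ and $p_a(H)=4$. Adjunction gives an exact sequence
$$0\to H^0(K_Y)\to H^0(H)\to\bigoplus_{i=1}^4H^0(K_{\tilde T_i})\to H^1(K_Y).$$
The last map is dual to restriction on $H^1(\mathcal O)$. Since $T_i\times T_j\to E\times E$ is an isomorphism, any two summands together map isomorphically onto $H^1(K_Y)$. Hence $h^0(H)=3$, and a general section vanishes nowhere on the $\tilde T_i$. As $\tilde B$ meets these curves, $|H|$ has no fixed component.

The net $|H|$ is not composed with a pencil, because $H^2=3$ is positive and squarefree. By Bertini's theorem its general member is integral. The image of this member in $E\times E$ has a triple point at the origin and geometric genus at most four.

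A curve has only finitely many triple points, so the translates of these curves form a family of dimension $2+2=4$. It is therefore a maximal family of genus four. With Lemma 4.1, this proves the "if" part of Theorem 2.

### Genus one

Take coordinates $[a:b:d]$ on $\mathbf P^2$, and put $c=-a-b$. Let $Y$ now be the minimal resolution of
$$w^2=abc\,(d+a)(d+b)(d+c).$$
No four of the six branch lines are concurrent, so $Y$ is a K3 surface. Let $\Gamma_1,\dots,\Gamma_4$ be the rational curves lying over the first four lines. We use two elliptic fibrations on $Y$.

The point $d+b=d+c=0$ lies on no other branch line. The lines through it define an elliptic fibration, with fibre class $F$ and sections $\Gamma_1,\dots,\Gamma_4$. These sections are the fixed points of the covering involution on the generic fibre. So the group $G\cong(\mathbf Z/2)^2$ of $2$-torsion translations permutes them simply transitively. This group acts symplectically, and the minimal resolution $X$ of $Y/G$ is a K3 surface.

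Projection to $[a:b]$ defines a second elliptic fibration, with fibre class $F'$ and origin $d=\infty$. Over $abc=0$ it has three fibres of type $I_0^*$, with central components $\Gamma_1,\Gamma_2,\Gamma_3$. The curve $\Gamma_4$ is a section.

Torsion sections inject into the group $\mathbf C\times(\mathbf Z/2)^2$ of an $I_0^*$ fibre [Mi, VII.3.3]. The section $(d,w)=(0,abc)$ is not $2$-torsion, so it has infinite order. Let $\varphi$ be translation by twice this section. It preserves each component of the three $I_0^*$ fibres. It therefore fixes four points of each central component, and so is the identity on $\Gamma_1\cup\Gamma_2\cup\Gamma_3$.

The action of $\varphi$ on $\mathrm{NS}(Y)$ has infinite order and fixes the isotropic class $F'$. It is thus parabolic, and the rays spanned by $\varphi^n_*F$ converge to the ray of $F'$. Every nontrivial element of $G$ sends $\Gamma_4$ to a component of a fibre of $F'$, so none of them preserves the ray of $F'$. For large $n$, the class $\varphi^n_*F$ therefore has trivial stabilizer in $G$.

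A general member of $|\varphi^n_*F|$ then maps birationally onto its image in $X$. It has the form $\varphi^n(F_t)$ for a fibre $F_t\in|F|$, so it contains the three points $F_t\cap\Gamma_i$, $i\le3$. These lie in one free $G$-orbit. The images thus form a one-dimensional family of genus one curves, each with a point of multiplicity at least three. This completes the proof of Theorem 3. ∎

## 5. The classification in genus four

It remains to prove the "only if" part of Theorem 2. Suppose that a maximal family of genus four has non-nodal general member. By §3, the curves $C_v$ are non-hyperelliptic and have a triple point satisfying (2) and (3). Write $\mathcal D=\sum p_j(V)\subset\mathcal C$.

The map $x$ is a submersion, and $X$ contains at most countably many rational curves. Choose $v_0$ so that **$x_0=x(v_0)$ lies on no rational curve**. We freely shrink $V$ around $v_0$. Choose coordinates $y_1,y_2$ centred at $x_0$ with $\omega=dy_1\wedge dy_2$, and put $x_i=y_i\circ x$.

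We will show that the curves with triple point at $x_0$ sweep out a triple plane, and that this triple plane is birational to $E\times E$. Step 2 uses the idea of linearizing a neighbourhood of a rational curve by transverse fibrations, as in [FL]. Commuting quadratic vector fields related to $E\times E$, similar to those of Step 4, occur in [G].

### Step 1. Vector fields along the fibres of $f$

By (3), the canonical model of $C_v$ lies on a quadric cone, and is a smooth sextic in $\mathbf P(1,1,2)$. So there are meromorphic functions $u,\zeta$ on $\mathcal C$, with poles bounded by $\mathcal D$ and $2\mathcal D$, satisfying
$$\Phi:=\zeta^3+a_4(u)\zeta+a_6(u)=0,\qquad\deg a_k\le k.$$
Polynomials in $u$ will always have coefficients holomorphic on $V$. The monomials $u^i\zeta^j$ with $j\le2$ and $i+2j\le n$ form a basis of $H^0(C_v,nD)$. The function $\zeta/u^2$ takes distinct values at $p_1,p_2,p_3$.

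The form $\theta=du/\Phi_\zeta$ has divisor $2D$. Let $e_0,e_1,e_2,e_3$ be the vector fields on $V$ corresponding to $\theta,u\theta,u^2\theta,\zeta\theta$. Then $\ker dx=\langle e_0,e_1\rangle$. We also regard the $e_k$ and $\partial_u$ as vector fields on $V\times\mathbf P^1$, and hence as meromorphic vector fields on $\mathcal C$.

The bundle $\ker df$ projects isomorphically onto $\{(c,w):\sigma_w(c)=0\}\subset\pi^*T_V$. Let $L,M,N$ be the meromorphic sections of $\ker df$ lying over
$$e_1-ue_0,\qquad e_2-ue_1,\qquad e_3-\zeta e_0 .$$
They are holomorphic off $\mathcal D$.

If $dx(w)=0$, the lift of $w$ to $\ker df$ at $p_j$ is $dp_j(w)$, which is tangent to $\mathcal D$. Put $N'=N-(\zeta/u)L$; this field lies over $e_3-(\zeta/u)e_1$. Then $L/u$, $M/u$ and $N'/u$ are holomorphic near $\mathcal D$ and tangent to it. Therefore
$$L,\ M,\ N'\ \text{ raise pole orders along }\mathcal D\text{ by at most one.}\tag{5}$$

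In particular, $L(u)$ and $M(u)$ are combinations of $1,u,u^2,\zeta$. For a general constant $c$, Lemma 2.2 gives
$$\beta(e_1-ce_0,e_3)=\sum_{u=c}\Omega\bigl(L-L(u)\partial_u,\ e_3\bigr)=\sum_{u=c}\frac{L(u)\,\zeta}{\Phi_\zeta}.$$
The sums $\sum\zeta^k/\Phi_\zeta$ equal $0,0,1$ for $k=0,1,2$. So the right side is the coefficient of $\zeta$ in $L(u)$, and by (2) it vanishes. In the same way, the coefficient of $\zeta$ in $M(u)$ is $\kappa:=\beta(e_2,e_3)$, which is nowhere zero.

Thus $a:=L(u)$ is a polynomial in $u$ of degree at most two. By (5), $N(u)$ has pole order at most three. So $N(u)=q(u)+\zeta r(u)$, with $\deg q\le3$ and $\deg r\le1$. Moreover,
$$N'(u)=q+\zeta\,(r-a/u)$$
has pole order at most two. Since $\zeta/u^2$ is nonconstant on $D$, this forces $\deg(a-ur)\le1$.

In summary,
$$L=e_1-ue_0+a\,\partial_u,\qquad M=\bar M+\zeta\kappa\,\partial_u,\qquad N=\bar N+\zeta\,(r\partial_u-e_0),$$
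where $L,\bar M,\bar N$ come from $V\times\mathbf P^1$.

### Step 2. Two first integrals

There is an invertible matrix $(\alpha_i,\gamma_i)$ of functions on $V$ such that the fields $\xi_i=\alpha_iM+\gamma_iN$ satisfy $\xi_i(x_j)=\delta_{ij}$. After a unimodular linear change of $y_1,y_2$, we may assume that $\gamma_1\gamma_2\ne0$. Write
$$\xi_i=\bar\xi_i+\zeta\eta_i,\qquad\eta_i=\alpha_i\kappa\,\partial_u+\gamma_i(r\partial_u-e_0).$$

The bracket $[L,\xi_i]$ lies in $\ker df$ and kills $x_1,x_2$, so it is a multiple of $L$. On the other hand,
$$[L,\xi_i]=[L,\bar\xi_i]+L(\zeta)\eta_i+\zeta[L,\eta_i].$$
Expand in the basis $1,\zeta,\zeta^2$ over the meromorphic functions on $V\times\mathbf P^1$. The coefficient of $\zeta$ shows that $[L,\eta_i]\in\langle L,\eta_i\rangle$.

With $r_i=r+\alpha_i\kappa/\gamma_i$, this integrable distribution is spanned by
$$e_0-r_i\,\partial_u\qquad\text{and}\qquad e_1+(a-ur_i)\,\partial_u .$$
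Both coefficients have degree at most one in $u$. So the distribution is a flat connection on $V\times\mathbf C$ along the fibres of $x$, with affine parallel transport. Transport the function $u$ from a slice transverse to these fibres. We obtain polynomials $s,t$ of degree exactly one in $u$ with
$$Ls=\eta_2s=0,\qquad Lt=\eta_1t=0 .$$
Since $\gamma_2\eta_1-\gamma_1\eta_2$ is $\partial_u$ times a nowhere zero function on $V$, both $\eta_1s$ and $\eta_2t$ are nowhere zero functions on $V$.

Write $t=ms+n$, with $m,n$ functions on $V$. The equation $\eta_1t=0$ gives $e_0m=0$ and $e_0n\ne0$. Then $Lt=0$ gives $e_1m\ne0$. So $m,n$ are local coordinates on $x^{-1}(x_0)$. Let $\Lambda\subset x^{-1}(x_0)$ be a small ball around $v_0$ in these coordinates.

The map $(1:s:t):\Lambda\times\mathbf P^1\to\mathbf P^2$ is the universal family of the lines $t=ms+n$. It is a submersion with connected fibres, and these are tangent to $L$. Its image $U_0$ is a connected neighbourhood of a line. By the Hartogs–Levi extension theorem, every meromorphic function on $U_0$ is rational.

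### Step 3. A triple plane

Let $\mathcal R_k$ be the space of meromorphic functions on $\mathcal C$ that are killed by $L$ and have poles bounded by $k\mathcal D$. Since $[L,\xi_i]$ is a multiple of $L$, (5) gives $\xi_i\mathcal R_k\subset\mathcal R_{k+1}$.

The function $z=\xi_1s\in\mathcal R_2$ has nowhere zero $\zeta$-coefficient. So each element of $\mathcal R_k$ can be written uniquely as $A_0+A_1z+A_2z^2$, with $A_j$ a polynomial in $u$ of degree at most $k-2j$. Applying $L$ shows that $LA_j=0$.

Over $\Lambda$, each $A_j$ therefore descends to $U_0$. It is rational, with poles only at infinity, so it is a polynomial in $s,t$ of degree at most $k-2j$. Hence, over $\Lambda$, *every element of $\mathcal R_k$ is a polynomial in $s,t,z$ of degree at most $k$ for the weights $1,1,2$.*

Rescale $t$ by a constant so that $\xi_2t$ has $z$-coefficient $1$ over $\Lambda$. Then replace $z$ by $(\xi_1s+\xi_2t)/2$. Over $\Lambda$ we now have
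$$\xi_1s=z+P_*,\qquad\xi_1t=R_*,\qquad\xi_2s=S_*,\qquad\xi_2t=z-P_*,\tag{6}$$
with $P_*,R_*,S_*\in\mathbf C[s,t]$ of degree at most two.

Expanding $z^3\in\mathcal R_6$ gives a relation $F(s,t,z)=0$ over $\Lambda$, of weighted degree six and monic in $z$. It defines a surface $Z\subset\mathbf P(1,1,1,2)$ that misses the vertex and is a triple cover of $\mathbf P^2$. The preimage of the line $v\in\Lambda$ is the smooth curve $C_v$. So $Z$ is smooth along an ample divisor. It thus has isolated singularities, and is normal and Gorenstein.

Let $B\subset Z$ be the preimage of the line at infinity. Its equation is the part $b$ of $F$ of weighted degree six. The curve $B$ is reduced, because it meets $C_v$ in three distinct points. We have
$$B^2=3,\qquad\operatorname{div}(ds\wedge dt/F_z)=B,\qquad\chi(\mathcal O_Z)=4 .$$
The last equality holds because $\mathcal O_Z$ pushes forward to $\mathcal O\oplus\mathcal O(-2)\oplus\mathcal O(-4)$.

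Let $U\subset Z$ be the preimage of $U_0$. The map $\mathcal C|_\Lambda\to U$ is a base change of $\Lambda\times\mathbf P^1\to U_0$. So it is a submersion with connected fibres, and $f$ is constant on these fibres.

The map $f$ lifts to a map $\mathcal C|_\Lambda\to\mathrm{Bl}_{x_0}X$. This lift is a submersion off $\mathcal D$, because $\theta$ does not vanish there. It is also a submersion along $\mathcal D$, by Lemma 2.1 applied to $u\theta$. It therefore descends to a local biholomorphism $U\to\mathrm{Bl}_{x_0}X$, under which the exceptional curve pulls back to $B\cap U$.

Meromorphic functions on $U$ are rational, as one sees by expanding them in $1,z,z^2$. We thus obtain a dominant rational map
$$\rho:Z\dashrightarrow X$$
contracting $B$ to $x_0$. The forms $\rho^*\omega$ and $ds\wedge dt/F_z$ have the same divisor on $U$, and every curve in $Z$ meets $U$. After rescaling $F$ by a constant,
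$$\rho^*\omega=ds\wedge dt/F_z.\tag{7}$$

### Step 4. The curve $B$ is irreducible with four cusps

Near $p_j(v_0)$, put $X_i=y_i\circ f-x_i$. By Step 3, the map $(x_1,x_2,X_1,X_2)$ lifts to a submersion into $\mathbf C^2\times\mathrm{Bl}_0\mathbf C^2$, with fibres tangent to $L$. Each $\phi\in\mathcal R_k$ is therefore locally a function of these four variables. It has a Laurent expansion in terms homogeneous in $(X_1,X_2)$ of degree at least $-k$. Let $\hat\phi$ be the term of degree $-k$, evaluated at $x=x_0$.

In these variables $\xi_i=\partial/\partial x_i-\partial/\partial X_i$. Hence
$$\widehat{\xi_i\phi}=-\partial\hat\phi/\partial X_i .$$
By (6), the map $(\hat s,\hat t,\hat z)$ sends the commuting fields $-\partial/\partial X_i$ to fields
$$G_1=(z+P)\partial_s+R\,\partial_t+c_1\partial_z,\qquad G_2=S\,\partial_s+(z-P)\partial_t+c_2\partial_z .$$
Here $P,R,S$ are quadratic forms in $s,t$, and $c_1,c_2$ are weighted cubic forms.

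The leading part of (7) is $d\hat s\wedge d\hat t=b_z\,dX_1\wedge dX_2$, and $b_z\ne0$ at $p_j$. As $j$ varies, the maps $(\hat s,\hat t,\hat z)$ therefore cover open subsets of all components of the reduced cone $b=0$ in $\mathbf C^3$. On that cone,
$$[G_1,G_2]=0,\qquad G_1\times G_2=\nabla b.\tag{8}$$
All components of these equations have weighted degree less than six. So (8) holds identically on $\mathbf C^3$.

We now solve (8). Taking the curl of the second equation and using the first gives $\operatorname{div}G_1=\operatorname{div}G_2=0$. The first two components of the bracket give
$$c_1=G_1P+G_2R,\qquad c_2=G_1S-G_2P .$$
So the two divergences are $2(P_s+R_t)$ and $2(S_s-P_t)$. Their vanishing means that
$$R=-h_{ss},\qquad P=h_{st},\qquad S=h_{tt}$$
for a binary quartic $h$.

Put $\Delta=h_{st}^2-h_{ss}h_{tt}$. Substitution gives $c_1=\Delta_s$ and $c_2=\Delta_t$. The last component of the bracket becomes
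$$2h_{st}\Delta_{st}-h_{ss}\Delta_{tt}-h_{tt}\Delta_{ss}=0.\tag{9}$$
Euler's formula, applied to $\nabla b=G_1\times G_2$, gives
$$b=\tfrac13z^3-\Delta z+\tfrac12(h_t\Delta_s-h_s\Delta_t).\tag{10}$$
Both formulas are covariant under $\mathrm{SL}_2$, so we may put $h$ in normal form.

Suppose first that $h$ has no simple root. Then we may take $h=\lambda s^2t^2$ or $h=\lambda s^4$. In the first case the left side of (9) is $288\lambda^3s^2t^2$, so $\lambda=0$. In both cases $b=z^3/3$, which is impossible since $B$ is reduced.

So $h$ has a simple root, and we may take $h=s^3t+\lambda st^3+\mu t^4$. Then
$$\Delta=9(s^4-2\lambda s^2t^2-8\mu st^3+\lambda^2t^4),$$
and the left side of (9) equals $-864\lambda h$. Hence $\lambda=0$, and (10) reads $3b=z^3-27b_4z+54b_6$, where
$$b_4=s^4-8\mu st^3,\qquad b_6=s^6+20\mu s^3t^3-8\mu^2t^6 .$$
The discriminant of this cubic in $z$ is a nonzero multiple of
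$$b_4^3-b_6^2=-64\mu\,h^3 .$$
As $B$ is reduced, $\mu\ne0$. Then $h$ has four simple roots, and $b_4$ vanishes at none of them. Over each of them, the cubic has one double and one simple root, and the discriminant vanishes to order three.

Thus the singularities of $B$ are exactly four ordinary cusps $o_1,\dots,o_4$. Since $B$ is connected and unibranch, it is irreducible.

### Step 5. The points $o_i$ are non-rational singularities of $Z$

Suppose that $\rho$ is regular at $o_i$, and let $\ell$ be a local equation of $B$. Then $y_k\circ\rho=\ell\phi_k$, with $\phi_k$ holomorphic. By (7) and adjunction,
$$\operatorname{Res}_B\frac{\rho^*\omega}{\ell^2}=\phi_1\,d\phi_2-\phi_2\,d\phi_1$$
generates the dualizing sheaf of $B$ at $o_i$. This form is holomorphic on the normalization of $B$. A generator at a cusp has a double pole there, so we have a contradiction.

Thus $\rho$ is undefined at $o_i$. By Zariski's main theorem, the total transform of $o_i$ is a connected curve in $X$. It passes through $x_0$, because $B$ is contracted to $x_0$. If $Z$ were smooth at $o_i$, or had a rational singularity there, this curve would be a union of rational curves. That contradicts the choice of $x_0$.

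### Step 6. The surface $Z$ is birational to $E\times E$

Let $\nu:Y\to Z$ be the minimal resolution, and $\tilde B$ the strict transform of $B$. The form $\rho^*\omega$ is holomorphic on $Y$, with divisor
$$K_Y=\nu^*B-\sum_oW_o=\tilde B+K' .$$
Here $o$ runs over the non-rational singularities of $Z$. Since $Z$ is Gorenstein, $W_o$ is an effective integral divisor whose support is all of $\nu^{-1}(o)$. The divisor $K'$ is effective and $\nu$-exceptional. By Step 5,
$$\tilde B^2+K'\cdot\tilde B=K_Y\cdot\tilde B=3-\sum_oW_o\cdot\tilde B\le-1 .$$
So $\tilde B$ is a $(-1)$-curve and equality holds. This gives $K'\cdot\tilde B=0$ and $W_{o_i}\cdot\tilde B=1$. It also shows that there are no other non-rational singularities on $B$. There are none off $B$, since $K_Y$ is effective.

The resolution is minimal, so $K'^2=K_Y\cdot K'\ge0$. Negative definiteness gives $K'=0$. Contracting $\tilde B$ thus produces a smooth projective surface $A$ with trivial canonical bundle. Each non-rational singularity lowers $\chi(\mathcal O)$ by at least one, so $\chi(\mathcal O_A)\le4-4=0$. Hence $A$ is abelian. Take the image of $\tilde B$ as its origin.

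We have $\nu^*B=\tilde B+\sum W_{o_i}$, and intersecting with $W_{o_i}$ gives $W_{o_i}^2=-1$. The image $T_i\subset A$ of $W_{o_i}$ pulls back to $W_{o_i}+\tilde B$. Therefore
$$T_i^2=0,\qquad T_i\cdot T_j=1\quad(i\ne j).$$
An effective divisor of square zero on an abelian surface is a sum of translates of an elliptic curve. So each $T_i$ is a single elliptic curve through the origin.

It follows that $A=T_1\times T_2$, and that $T_3$ is the graph of an isomorphism. Use it to identify the two factors. Then $T_4$ is the graph of an automorphism $\psi$ such that $1-\psi$ is also an automorphism. As a complex number, $\psi$ satisfies $|\psi|=|1-\psi|=1$, so it is a primitive sixth root of unity. Hence $T_1\cong E$, and $\rho$ gives a dominant rational map $E\times E\dashrightarrow X$. This proves Theorem 2. ∎

The proof also identifies the curves. We have $C_{v_0}\in|\nu^*B|=|\sum T_i-3\tilde B|$, so a very general member of any genus four counterexample is the image of a member of the net constructed in §4.
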